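# Higher Deligne–Lusztig theory for arbitrary reductive $p$-adic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** The existing theory of higher Deligne–Lusztig representations starts from unramified or tamely ramified maximal tori. We define such representations for an arbitrary connected reductive group over a non-archimedean local field, with no condition on the ramification or on the residue field. The input is an unramified twisted Levi subgroup, together with a representation that is stable for an iterated problem of geometric invariant theory. We express the resulting representations through classical Deligne–Lusztig characters of finite reductive groups, and prove the inner product formula. As an application, every irreducible supercuspidal representation of every reductive $p$-adic group is realized by this construction.

## 1. Introduction

### 1.1. Background and motivations

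Let $G$ be a connected reductive group over a non-archimedean local field $k$, with residue field $\mathbb F_q$ of characteristic $p$. Deligne and Lusztig [DL] showed that every irreducible representation of a finite reductive group occurs in one of their cohomological inductions. Lusztig [L79], [L04] proposed an analogue for $G(k)$, starting from characters of unramified maximal tori.

Nie [N], building on Chen–Stasinski [CS] and Chan [Ch], decomposed these higher Deligne–Lusztig representations under a condition on $p$. He deduced that, for large $q$, they realize the supercuspidal representations of Yu [Yu] attached to unramified data. Ivanov and Nie [IN] extended the construction to tamely ramified tori and Howe factorizable characters. Liu, Nie and Yu [LNY1], [LNY2] treated unramified tori for all $p$. See also [FS] and [Ta] for small $p$.

Tame tori do not account for all supercuspidal representations, already for $\mathrm{GL}_p$. Extending Lusztig's construction to ramified situations is Problem 3 of Boyarchenko [B12]. In the wild case there is in general no Howe factorization and no chain of tame twisted Levi subgroups. It is therefore unclear which finite reductive group should carry the depth zero part of a representation. In this paper we construct that group, and obtain a theory which reaches every supercuspidal representation.

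### 1.2. The decomposition

Let $\breve k$ be the completed maximal unramified extension of $k$, with Frobenius $F$. For a point $x$ of the building of $G$, let $G_{x,r}\subseteq G(k)$ be the Moy–Prasad subgroups. Let $\mathbf G_{x,r}$ be the corresponding algebraic groups over $\mathbb F_q$, truncated at a large level, and put $\mathsf G_x=\mathbf G_{x,0}/\mathbf G_{x,0+}$.

For $r>0$, the theory of Boyarchenko and Drinfeld divides the irreducible representations of $\mathbf G_{x,r}^F$ into finite packets. These are labelled by objects $e$ which depend only on the group over $\overline{\mathbb F}_q$. A label $e$ determines, up to conjugacy, a label $e_+$ for $\mathbf G_{x,r+}$. Let $[e]$ be the $\mathbf G_{x,0+}$-orbit of $e$, and let $\Gamma_e\subseteq\mathsf G_x$ be the stabilizer of $[e]$. We show that the classes lying over $[e_+]$ form an affine variety with an action of $\Gamma_{e_+}$.

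Starting from the trivial representation at the truncation level, we call $e$ *polystable* if $e_+$ is polystable and the $\Gamma_{e_+}$-orbit of $[e]$ is closed. We call $e$ *stable* if, moreover, $\Gamma_e^\circ$ is the reduction of the maximal unramified central torus of $G$. The same words apply to the members of the packet. This sequence of closed orbits replaces the Howe factorization.

**Proposition 1.1** (Corollary 4.2). *Let $\rho$ be a polystable representation of $G_{x,0+}$. Let $\mathbf J\subseteq \mathbf G_{x,0}$ be the connected stabilizer of its label. Then $\mathsf L=\mathbf J/\mathbf G_{x,0+}$ is reductive, and $\rho$ has a canonical extension $\kappa$ to $J=\mathbf J^F$.*

A *Deligne–Lusztig datum* is a triple $(M,x,\phi)$ as follows.

- $M\subseteq G$ is a $k$-subgroup which becomes a Levi subgroup of a parabolic subgroup over $\breve k$, and $x$ lies in the building of $M$ over $k$.
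- $\phi=\theta\otimes\sigma$ is a representation of $\mathbf T^F$, where $\mathbf T=\mathbf S\times\mathbf M_{x,0+}$ and $\mathbf S$ is the Teichmüller part of the maximal unramified central torus of $M$.
- $\theta$ is any character of $\mathbf S^F$, and $\sigma$ is stable for $M$.

The datum is *elliptic* if $Z(M)/Z(G)$ is anisotropic. When $M$ is an unramified maximal torus, $\phi$ is an arbitrary character of $M_{x,0}$, as in Lusztig's setting. At the other extreme, the stable functionals of Reeder–Yu [RY] give data with $M=G$.

Choose opposite parabolic subgroups $MU$ and $M\overline U$ over $\breve k$. Let $\mathbf U_{x,0}$ and $\overline{\mathbf U}_{x,0+}$ be the corresponding subgroups of $\mathbf G_{x,0}$ and $\mathbf G_{x,0+}$. Put
$$Z_{M,U}=\{g\in\mathbf G_{x,0};\ g^{-1}F(g)\in\overline{\mathbf U}_{x,0+}\mathbf U_{x,0}\},\qquad \mathcal R_M^G(\phi)=H_c^*(Z_{M,U},\overline{\mathbb Q}_\ell)\otimes_{\mathbf T^F}\phi .$$

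**Theorem 1.2** (§5). *Let $(M,x,\phi)$ be a Deligne–Lusztig datum.*

1. *The pair $(M,\sigma)$ determines a polystable representation $\rho$ of $G_{x,0+}$, a character $\xi$ of $\mathbf S^F$ and a sign, such that*
$$\mathcal R_M^G(\phi)=\pm\operatorname{ind}_J^{\mathbf G_{x,0}^F}\big(\kappa\otimes R_{\mathbf S}^{\mathsf L}(\theta\xi)\big).$$
*Here $\mathbf S$ is a maximal torus of $\mathsf L$, and $R_{\mathbf S}^{\mathsf L}$ is classical Deligne–Lusztig induction. In particular, $\mathcal R_M^G(\phi)$ is independent of $U$.*
2. *For a second datum $(M',x,\phi')$,*
$$\langle\mathcal R_M^G(\phi),\mathcal R_{M'}^G(\phi')\rangle=\#\{g\in\mathbf G_{x,0}^F/\mathbf T^F;\ {}^g(\mathbf T,\phi)\cong(\mathbf T',\phi')\}.$$

**Remark 1.3.** The shape of the formula is that of the main theorem of [N]. Enlarging $U$ by part of $\overline U$ follows [CS] and [N], and the variety $Z_{M,U}$ is a Frobenius-twisted form of the functors of Dat [Da] and Crisp–Meir–Onn [CMO]. Parahoric induction from twisted Levi subgroups appears in [Ch]. We do not compare $Z_{M,U}$ with Lusztig's original varieties, and we do not compute $\xi$.

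### 1.3. Application

The following result holds for every $G$, $p$ and $q$.

**Theorem 1.4** (§6.3). *Let $\pi$ be an irreducible smooth representation of $G(k)$.*

1. *There is a Deligne–Lusztig datum with $\langle\mathcal R_M^G(\phi),\pi\rangle_{G_{x,0}}\neq0$.*
2. *If $\pi$ is supercuspidal, every such datum is elliptic. Moreover, $\pi$ is a direct summand of the compact induction, from $Z(G)(k)G_{x,0}$, of a constituent of $\mathcal R_M^G(\phi)$ extended by the central character of $\pi$.*
3. *Consider all data such that $\mathcal R_M^G(\phi)$ shares a constituent with $\pi$. The triple formed by $M$, the image of $x$ in the reduced building of $M_{\breve k}$, and the label of $\sigma$ is unique up to $G(\breve k)$-conjugacy.*
4. *Let $(M,x,\phi)$ be elliptic, and suppose the stabilizer of $(\mathbf T,\phi)$ in $\mathbf G_{x,0}^F$ lies in $\mathbf M_{x,0}$. Then $\pm\mathcal R_M^G(\phi)$ is a genuine representation. If it shares a constituent with $\pi$, then $\pi$ is supercuspidal.*

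We also prove that every supercuspidal representation is built, as in Yu's construction, from $\kappa\otimes\tau$ with $\tau$ a cuspidal representation of the finite reductive group $\mathsf L^F$ (Theorem 6.2).

**Remark 1.5.** Theorem 6.2 includes compact induction from an open subgroup that is compact modulo the center; compare [BK], [St], [Fi] and [We]. Our concern is the finer geometric structure of the inducing representation, namely the reductive group $\mathsf L$ and the cohomological realization. The stable representations are the input of the theory, as characters of tori are in [DL]. They are described by the recursion above, and we give no closed list of them.

**Remark 1.6.** The use of invariant theory at the first step of the recursion is due to Moy–Prasad [MP] and Reeder–Yu [RY]. The representation $\kappa$ is modelled on the $\beta$-extensions of [BK] and [St]. The wall-crossing argument of §6.1 follows the pattern of [MP] and [Da].

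### 1.4. Structure of the paper

In §2 we study unipotent groups with a torus action. In §3 we construct $\kappa$ and prove the decomposition inside $\mathbf J$. In §4 we study polystable representations and show that every $\pi$ contains one. Theorems 1.2 and 1.4 are proved in §5 and §6.

### Conventions and notation

Coefficients are in $\overline{\mathbb Q}_\ell$, with $\ell\ne p$. A representation and its character are denoted by the same letter. We write $\varepsilon_H$ for averaging over a compact group $H$, and $\varepsilon_\rho$ for the projector onto the $\rho$-isotypic part $\pi_\rho$. Representations of two subgroups *intertwine* if they share a constituent on the intersection.

Varieties and linear algebraic groups over $\overline{\mathbb F}_q$ are taken up to perfection. This affects neither étale cohomology nor orbit closures. If $\mathbf K$ is defined over $\mathbb F_q$, we write $K=\mathbf K^F$ and $K_n=\mathbf K^{F^n}$. The constant sheaf on a subvariety $\Omega$ is $1_\Omega$, and $\delta_g=1_{\{g\}}$.

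If a cocharacter $\lambda$ acts on $\mathbf H$, then $\mathbf H^\lambda$ is the fixed subgroup, and $\mathbf H(\lambda)$ is the connected unipotent subgroup contracted by $\lambda(t)$ as $t\to0$. For connected unipotent $\mathbf H$, the product map $\mathbf H(-\lambda)\times\mathbf H^\lambda\times\mathbf H(\lambda)\to\mathbf H$ is an isomorphism. We often use that the $F$-stable maximal tori of a connected solvable group are conjugate under the rational points of its unipotent radical.

## 2. Representations of unipotent groups

### 2.1. Iwahori decompositions

Let $K$ be a finite group with subgroups $V,C,U$ such that $C$ normalizes $U$ and $V$, and $V\times C\times U\to K$ is bijective. Call $\rho\in\operatorname{Irr}K$ *split* if $\rho^U\ne0$ and $\rho^V\neq0$. The next lemma is essentially in [Da] and [CMO].

**Lemma 2.1.**

1. *The map $\rho\mapsto\rho^U$ is a bijection from the split representations onto $\operatorname{Irr}C$. Let $i=i_K$ be its inverse. For $\rho=i(\sigma)$, the map $\varepsilon_U:\rho^V\to\rho^U$ is bijective, and $\rho$ is the only irreducible representation not killed by $\varepsilon_U\varepsilon_\sigma\varepsilon_V$.*
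2. *Let $K'=V'C'U'$ be a subgroup with a compatible decomposition. If $\sigma'\subseteq\sigma|_{C'}$, then $i_{K'}(\sigma')\subseteq i_K(\sigma)|_{K'}$.*
3. *If $N=(N\cap U)(N\cap V)$ is a subgroup and $\rho$ is split, then $\varepsilon_N$ is injective on $\rho^V$.*

*Proof.* Since $K=(CV)(CU)$ and $CV\cap CU=C$, Mackey's formula gives
$$\sum_\rho[\rho^U:\sigma][\rho^V:\sigma']=\delta_{\sigma,\sigma'}.$$
A split $\rho$ is spanned by $U\rho^V$, so $\varepsilon_U\rho^V=\rho^U$. This proves (1). For (2), the operator $\varepsilon_U\varepsilon_{\sigma'}\varepsilon_V=\varepsilon_U(\varepsilon_{U'}\varepsilon_{\sigma'}\varepsilon_{V'})\varepsilon_V$ is nonzero on $i(\sigma)$. For (3), use $\varepsilon_U\varepsilon_N\varepsilon_V=\varepsilon_U\varepsilon_V$. ∎

### 2.2. Packets

Let $\mathbf K$ be a connected unipotent group over $\mathbb F_q$. Let $D(\mathbf K)$ be its constructible derived category over $\overline{\mathbb F}_q$, with convolution $*$ with compact supports. Let $D_{\mathbf K}(\mathbf K)$ be the conjugation-equivariant category, and $\widehat{\mathbf K}$ the set of its minimal idempotents. We use the following results.

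- **(B1)** [BD] Each $e\in\widehat{\mathbf K}$ has a morphism $\delta_1\to e$ which becomes an isomorphism after convolution with $e$. We have $e*e'=0$ for $e\ne e'$. Every nonzero $a\in D(\mathbf K)$ satisfies $e*a\neq0$ for some $e$.
- **(B2)** [BD] The category $eD_{\mathbf K}(\mathbf K)$ is the bounded derived category of a modular category. In particular, the convolution of two of its nonzero objects is nonzero.
- **(B3)** [B13] Each $e$ is fixed by a power of $F$. The set $\operatorname{Irr}K_n$ is the disjoint union of nonempty packets $\Pi_n(e)$, indexed by the $F^n$-stable $e$. Their size is bounded in terms of $e$. The trace function of $e$ on $K_n$ is $|K_n|^{-1}\sum_{\rho\in\Pi_n(e)}\rho(1)\rho$.
- **(B4)** [De] If $e$ is $F$-stable, Shintani descent carries the twisted characters of the $F$-stable members of $\Pi_n(e)$ to a basis of the span of $\Pi(e):=\Pi_1(e)$. In particular, $|\Pi(e)|=|\Pi_n(e)^F|$.

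We call $e$ the *label* of the members of $\Pi(e)$.

**Lemma 2.2.** *If $a,b\in eD(\mathbf K)$ are nonzero, then $a*\delta_g*b\ne0$ for some $g\in\mathbf K$.*

*Proof.* Let $a^\dagger$ be the pullback under inversion of the Verdier dual of $a$. The stalk of $a^\dagger*a$ at $1$ is dual to $R\operatorname{Hom}(a,a)$, so it is nonzero. Hence its compactly supported average $a'$ under conjugation is a nonzero object of $eD_{\mathbf K}(\mathbf K)$. So is the average $b'$ of $b*b^\dagger$. If all $a*\delta_g*b$ vanished, base change would give $a'*b'=0$, contrary to (B2). ∎

For a connected commutative unipotent group $\mathbf A$, let $\mathbf A^*$ be its Serre dual. This is a group of the same kind, parametrizing the multiplicative local systems on $\mathbf A$. Its rational points are the characters of $\mathbf A^F$. Integrating the universal local system over $\mathbf A^*$ gives a shift of $\delta_1$.

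**Lemma 2.3.** *Let $\mathbf N\subseteq\mathbf K$ be connected and normal, with $\mathbf A=\mathbf K/\mathbf N$ commutative. Say that $e\in\widehat{\mathbf K}$ lies over $f\in\widehat{\mathbf N}$ if $e*f\ne0$. Then the $f$ below a given $e$ form one $\mathbf K$-orbit. The $e$ over a given $f$ form one orbit under tensoring by $\mathbf A^*$.*

*Proof.* Both sets are nonempty by (B1), applied on a coset of $\mathbf N$ in the first case. They are stable under the stated actions. If $f$ and $f'$ lie below $e$, then $f*\delta_g*f'\ne0$ for some $g$ by Lemma 2.2. So $f={}^gf'$.

Let $e$ and $e'$ lie over $f$. Choose $g,h$ such that $a=f*e*\delta_g$ and $\delta_h*e'*f$ have nonzero restrictions $b$ and $b'$ to $\mathbf N$. These lie in $fD(\mathbf N)$, so $b'*\delta_n*b\ne0$ for some $n\in\mathbf N$. Hence $e'*b\ne0$. Up to shift, $b$ is the integral of $a\otimes\chi$ over $\chi\in\mathbf A^*$. Therefore $e'*(a\otimes\chi)\ne0$ for some $\chi$, and $e'=e\otimes\chi$. ∎

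By (B3), if a member of $\Pi_n(e)$ contains a member of $\Pi_n(f)$, then $e$ lies over $f$.

### 2.3. Cohomological induction

Let $\mathbf H$ be a connected group over $\mathbb F_q$, and put $\wp(g)=g^{-1}F(g)$. For $a\in D(\mathbf H)$, the group $H$ acts by left translation on $\mathcal D(a)=R\Gamma_c(\mathbf H,\wp^*a)$. Let $\mathrm{DL}(a)$ be the resulting virtual character. It depends only on the class of $a$ in the Grothendieck group. All complexes below are defined over finite fields.

**(D1)** We have $\mathcal D(a*b)\cong\mathcal D(b*F_*a)$. This follows from $\wp(gh)=h^{-1}\wp(g)F(h)$.

**(D2)** Let $\mathbf C\subseteq \mathbf H$ be connected and $F$-stable, and suppose it normalizes a locally closed subset $\Omega$. For $b\in D(\mathbf C)$,
$$\mathcal D(1_\Omega*b)\cong R\Gamma_c(\wp^{-1}\Omega)\otimes_C\mathcal D_{\mathbf C}(b).$$
Indeed, $(z,c)\mapsto(zc,\ c^{-1}\wp(z)c,\ \wp(c))$ is a $C$-torsor over $\{(g,w,c');\ \wp(g)=wc'\}$. For $\Omega=\{1\}$ this is ordinary induction.

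**(D3)** Let $a_n$ be the trace function of $a$ on $H_n$. For $\gamma\in H$, choose $y$ with $F^n(y)=\gamma y$, and put $\gamma_n=\wp(y)\in H_n$. This is the Shintani correspondence. The trace formula gives
$$\operatorname{tr}(\gamma F^n,\mathcal D(a))=O_{\gamma_n}(a_n):=\sum_{h\in H_n}a_n(h^{-1}\gamma_nF(h)).$$
As a function of $n$, this has the form $\sum c_j\alpha_j^n$ with $\sum c_j=\mathrm{DL}(a)(\gamma)$. Hence a polynomial identity between such sequences, valid for all sufficiently divisible $n$, implies the same identity between the values of $\mathrm{DL}$.

**(D4)** If $\mathbf H$ is unipotent and $e$ is $F$-stable, then $\mathrm{DL}(e*a)$ is the part of $\mathrm{DL}(a)$ lying in $\Pi(e)$. Indeed, by Schur's lemma, $O$ sends a matrix coefficient of $\rho\in\operatorname{Irr}H_n$ to a multiple of its twisted character if $\rho$ is $F$-stable, and to zero otherwise. Now apply (B3), (B4) and (D3).

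### 2.4. Torus actions

Let a torus $\mathbf S$ act on $\mathbf K$ over $\mathbb F_q$, and put $\mathbf C=\mathbf K^{\mathbf S}$. A cocharacter $\lambda$ of $\mathbf S$ is *regular* if $\mathbf K^\lambda=\mathbf C$. Fix one, and put $\mathbf U=\mathbf K(\lambda)$ and $\mathbf V=\mathbf K(-\lambda)$.

For every cocharacter $\mu$ of $\mathbf S$ we have $\mathbf K(\mu)=(\mathbf K(\mu)\cap\mathbf U)(\mathbf K(\mu)\cap\mathbf V)$. Suppose $\mathbf S$ splits over $\mathbb F_{q^n}$. By Lemma 2.1(3), a representation of $K_n$ which is split along $\lambda$ is split along every $\mu$. Moreover, $i:\operatorname{Irr}C_n\to\operatorname{Irr}K_n$ is independent of $\lambda$, and so commutes with $F$.

Let $\mathrm{pr}:\mathbf K=\mathbf V\mathbf C\mathbf U\to\mathbf C$ be the projection. For $a\in D(\mathbf K)$ we have
$$1_{\mathbf V}*a*1_{\mathbf U}\cong 1_{\mathbf V}*\mathrm{pr}_!a*1_{\mathbf U}.\tag{2.1}$$
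Note also that $1_{\mathbf K(\mu)}$ commutes with $D(\mathbf C)$.

**Lemma 2.4.** *There is a bijection $i$ from $\widehat{\mathbf C}$ onto the $\mathbf S$-stable elements of $\widehat{\mathbf K}$, independent of $\lambda$, such that $X_f:=1_{\mathbf V}*f*1_{\mathbf U}$ lies in $i(f)D(\mathbf K)$. If $f$ is $F$-stable, then $|\Pi(i(f))|=|\Pi(f)|$. If moreover $\mathbf S$ is split, then $\Pi(i(f))=i(\Pi(f))$.*

*Proof.* By (2.1), $e*X_f=1_{\mathbf V}*c_e*1_{\mathbf U}$, where $c_e=f*\mathrm{pr}_!e\in fD_{\mathbf C}(\mathbf C)$. Likewise $e'*e*X_f=1_{\mathbf V}*c_{e'}*c_e*1_{\mathbf U}$. By (B1) and (B2), exactly one $e=:i(f)$ satisfies $e*X_f\ne0$. The cone of $X_f\to e*X_f$ is then killed by all of $\widehat{\mathbf K}$, so it vanishes. Since $X_f$ is $\mathbf S$-stable, so is $e$.

If $i(f)=i(f')$, then $X_f*\delta_g*X_{f'}\neq0$ for some $g$. Writing $g\in\mathbf U\mathbf C\mathbf V$, we get $f=f'$.

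Taking trace functions and using Lemma 2.1(1), we obtain $i(\Pi_n(f))\subseteq\Pi_n(i(f))$ whenever $F^n$ fixes $f$ and $\mathbf S$ splits over $\mathbb F_{q^n}$. Hence $i$ is independent of $\lambda$ and commutes with $F$.

Now let $e$ be $\mathbf S$-stable, and let $N$ bound all $|\Pi_n(e)|$. For sufficiently divisible $n$, there is $s\in\mathbf S^{F^n}$ such that $t=s^{N!}$ satisfies $\mathbf K^t=\mathbf C$. This $t$ fixes every member of $\Pi_n(e)$. By Glauberman's theorem [Is, Chapter 13], $t$ fixes exactly $|\operatorname{Irr}C_n|$ irreducible representations of $K_n$. These must be the split ones. Therefore $e=i(f)$ for some $f$, and $\Pi_n(e)=i(\Pi_n(f))$.

The equality $|\Pi(i(f))|=|\Pi(f)|$ now follows from (B4). The last assertion follows by counting. ∎

For $\sigma\in\operatorname{Irr}C$, put $r_{\mathbf K}(\sigma)=H_c^*(\wp^{-1}(\mathbf V\mathbf U))\otimes_C\sigma$.

**Proposition 2.5.**

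1. *The virtual character $r_{\mathbf K}(\sigma)$ is independent of $\lambda$, and equals $\pm j_{\mathbf K}(\sigma)$ with $j_{\mathbf K}(\sigma)$ irreducible. For $F$-stable $f$, the map $j_{\mathbf K}:\Pi(f)\to\Pi(i(f))$ is bijective.*
2. *Let $\rho=j_{\mathbf K}(\sigma)$ and $s\in\mathbf S^F$, and put $\rho_s=j_{\mathbf K^s}(\sigma)$. Then $s$ fixes $\rho$. For each extension $\tilde\rho$ of $\rho$ to $\langle s\rangle\ltimes K$, there is a root of unity $\zeta$ such that $\tilde\rho(sh)=\zeta\rho_s(h)$ for all $h\in K^s$.*

Thus $\rho_s$ is the Glauberman correspondent of $\rho$, and depends only on $\rho$ and $s$.

*Proof.* We compute in Grothendieck groups. A *word* is a convolution $w$ of sheaves $1_{\mathbf K(\mu_j)}$. Put $P=1_{\mathbf V}*1_{\mathbf U}$. We claim that
$$1_{\mathbf V}*w*1_{\mathbf U}=P.\tag{a}$$
The map $\prod_j\mathbf K(\mu_j)\to\mathbf K\to\mathbf C$ is $\mathbf S$-invariant, and its source has a single fixed point. The complement of that point has a stratification by pieces $\mathbb G_m\times^\Delta Y$ with $\Delta$ finite. These contribute zero to the direct image. So $\mathrm{pr}_!w=\delta_1$, and (a) follows from (2.1).

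Let $P'=F_*P$. By (a), $P*P=P$ and $P'=P'*P*P'$. Hence
$$P*w*P'=(P*w*P'*P)*P'=P*P'.$$
For $b\in D(\mathbf C)$, (D1) now shows that $\mathrm{DL}(P*w*b)=\mathrm{DL}(P*w*P'*b)$ is independent of $w$. If $P_1$ is attached to another regular cocharacter, we get
$$\mathrm{DL}(P*b)=\mathrm{DL}(P*P_1*b)=\mathrm{DL}(P_1*P'*b)=\mathrm{DL}(P_1*b).$$

Let $\sigma\in\Pi(f)$. The Lang covering of $\mathbf C$ provides a local system $\mathcal E$ with $\mathrm{DL}_{\mathbf C}(\mathcal E)=\sigma$. Put $b=f*\mathcal E$. By (D2) and (D4), $r_{\mathbf K}(\sigma)=\mathrm{DL}(P*b)$. So $r_{\mathbf K}(\sigma)$ is independent of $\lambda$, and its constituents lie in $\Pi(i(f))$.

We may therefore compute inner products with $\Omega=F(\mathbf V\mathbf U)$ and $\Omega'=F(\mathbf U\mathbf V)$. As in [DL, §6], they are given by the $C\times C$-module $H_c^*(\Sigma)$, where
$$\Sigma=\{(z,z',y)\in\Omega\times\Omega'\times\mathbf K;\ zF(y)=yz'\}.$$
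Write $y=ucv$, and substitute $z_1=zF(u)$ and $z_1'=z'F(v)^{-1}$. The equation becomes $z_1F(c)=ucvz_1'$. The torus $\mathbf S$ acts on these coordinates and commutes with $C\times C$. Its fixed locus is $C$. Hence $r_{\mathbf K}$ is an isometry. Together with Lemma 2.4, this proves (1).

The action of $\mathbf S^F$ on $\wp^{-1}(\mathbf V\mathbf U)$ extends $r_{\mathbf K}(\sigma)$ to a virtual character of $\mathbf S^F\ltimes K$. By [DL, Theorem 3.2], its value at $sh$ is $r_{\mathbf K^s}(\sigma)(h)$ for $h\in K^s$. The average of a class function over $sK$ equals its average over $sK^s$. So the extended character has norm one, and (2) follows. ∎

## 3. The representation $\kappa$

In this section, $\mathbf J$ is a connected group over $\mathbb F_q$ with unipotent radical $\mathbf K$ and reductive quotient $\mathsf L$. We write $\bar g$ for the image of $g$ in $\mathsf L$. Fix $e\in\widehat{\mathbf K}$ stable under $\mathbf J$ and $F$.

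For a cocharacter $\mu$ of $\mathbf J$, put $\mathbf K_\mu=\mathbf K\mathbf J(\mu)$. This is a connected unipotent group with decomposition $\mathbf K(-\mu)\mathbf K^\mu\mathbf J(\mu)$. By Lemma 2.4, $e=i_{\mathbf K}(f)$ for some $f\in\widehat{\mathbf K^\mu}$. Put $e_\mu=i_{\mathbf K_\mu}(f)$.

### 3.1. The construction

**Proposition 3.1.** *Each $\rho\in\Pi(e)$ has a unique extension $\kappa=\kappa_\rho$ to $J$ such that $\det\kappa$ has $p$-power order and $\kappa|_{K_\mu}$ is split along $\mu$ for every rational cocharacter $\mu$ of $\mathbf J$. For such $\mu$,*
$$\kappa^{J(\mu)}=\kappa^{K(\mu)}\neq0,\qquad \Pi(e_\mu)=\{\kappa_\rho|_{K_\mu};\ \rho\in\Pi(e)\}.\tag{3.1}$$

*Proof.* Let $\mathbf S_0$ be a maximal split torus of $\mathbf J$. Let $\lambda$ be a cocharacter of $\mathbf S_0$ with the same centralizer in $\mathbf J$. By Lemma 2.4, $\rho=i_K(\sigma)$ for some $\sigma\in\operatorname{Irr}K^{\mathbf S_0}$.

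For $u\in J(\pm\lambda)$, the representation ${}^u\rho$ lies in $\Pi(e)$, so it is split. Its $K(\pm\lambda)$-invariants are isomorphic to those of $\rho$, so ${}^u\rho\cong\rho$. By Proposition 2.5, $\rho$ is also fixed by the rational points of an $F$-stable maximal torus containing $\mathbf S_0$. These elements, together with $K$, generate $J$. So $J$ fixes $\rho$.

The group $P=K_\lambda$ is a Sylow $p$-subgroup of $J$. The representation $\rho_P=i_P(\sigma)$ contains $\rho$ by Lemma 2.1(2), and its $K(-\lambda)$-invariants are irreducible. Hence it extends $\rho$. By the same lemma:

(a) if $\mathbf K\subseteq\mathbf K'\subseteq\mathbf K_\lambda$, with $\mathbf K'$ connected and stable under $F$ and $\mathbf S_0$, then $\rho_P|_{K'}=i_{K'}(\sigma)$.

Thus $\rho$ extends over every Sylow subgroup of $J/K$, the primes other than $p$ being automatic. So it has an extension $\kappa'$ to $J$ [Is, Corollary 11.31]. Write $\rho_P=\kappa'|_P\otimes\chi$, with $\chi$ a character of $P/K$.

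For $n\in N_J(\mathbf S_0)$, (a) shows that $\rho_P$ and ${}^n\rho_P$ agree on $P\cap{}^nP$. Since $J=PN_J(\mathbf S_0)P$, we get $\chi={}^g\chi$ on $P\cap{}^gP$ for every $g\in J$. By the stable element theorem [CE, XII.10.1], $\chi$ extends to $J/K$. Hence $\rho_P$ extends to $J$.

Every rational $\mu$ is $J$-conjugate to a cocharacter of $\mathbf S_0$ with $\mathbf K_\mu\subseteq\mathbf K_\lambda$. So, by (a), every extension of $\rho_P$ has the splitting property. Conversely, a split extension of $\rho$ to $K_\mu$ is unique, because its $K(-\mu)$-invariants are prescribed. So the splitting property determines $\kappa$ up to a character of order prime to $p$. As $\rho(1)$ is a power of $p$, exactly one twist satisfies the determinant condition.

Finally, $\kappa^{J(\mu)}$ is a nonzero submodule of the irreducible $K^\mu$-module $\kappa^{K(\mu)}$. The second part of (3.1) follows from Lemma 2.4. ∎

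### 3.2. Green functions

Let $\mathbf S$ be an $F$-stable maximal torus of $\mathbf J$. Choose a cocharacter $\lambda$ of $\mathbf S$ with $\mathbf J^\lambda=\mathbf S\times\mathbf C$, and keep the notation of §2.4. Given $\rho\in\Pi(e)$, Proposition 2.5 provides a unique $\sigma\in\operatorname{Irr}C$ and sign $\eta$ with $r_{\mathbf K}(\sigma)=\eta\rho$. Put
$$Y=\wp^{-1}(\mathbf V\mathbf J(\lambda))\subseteq\mathbf J.$$
Let $Q_{\mathbf S}^{\mathsf L}$ be the classical Green function.

**Lemma 3.2.** *For every $p$-element $u\in J$,*
$$(H_c^*(Y)\otimes_C\sigma)(u)=\eta\,|\mathbf S^F|\,\kappa(u)\,Q_{\mathbf S}^{\mathsf L}(\bar u).$$

*Proof.* Take $b$ as in the proof of Proposition 2.5, and put $a=1_{\mathbf V}*b*1_{\mathbf U}$. Then $a\in eD(\mathbf K)$ and $\mathrm{DL}_{\mathbf K}(a)=\eta\rho$. For sufficiently divisible $n$, write
$$a_n(h)=\sum_{\nu\in\Pi_n(e)}\operatorname{tr}(A_\nu\nu(h)),\qquad A_\nu\in\operatorname{End}(\nu).$$
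Using Proposition 3.1 over $\mathbb F_{q^n}$, extend $a_n$ to $J_n$ by $\tilde a(g)=\sum_\nu\operatorname{tr}(A_\nu\kappa_\nu(g))$.

Let $\mu$ be a cocharacter of $\mathbf J$ defined over $\mathbb F_{q^n}$. By (3.1), the trace function of $a*e_\mu$ is $|\mathsf L(\mu)^{F^n}|^{-1}\tilde a$ on $K_{\mu,n}$.

Put $\Phi(g)=\sum_{h\in K_n}\tilde a(h^{-1}gF(h))$. Only the $F$-stable $\nu$ contribute. For these, $\kappa_\nu$ is $F$-stable by uniqueness, and by Schur's lemma the contribution is a multiple of the twisted character of $\kappa_\nu$. So $\Phi$ is invariant under $F$-conjugation by all of $J_n$. Therefore
$$O_g\big((a*e_\mu)_n\big)=|\mathsf L(\mu)^{F^n}|^{-1}\,\Phi(g)\,O_{\bar g}(1_{\mathsf L(\mu)}).$$

Apply this to $\lambda$ and to a rational cocharacter $\lambda_0$ defining a Borel subgroup of $\mathsf L$. Eliminating $\Phi$ and using (D3), we obtain
$$\mathrm{DL}_{\mathbf J}(a*e_\lambda)\cdot\mathrm{DL}_{\mathsf L}(1_{\mathsf L(\lambda_0)})=\mathrm{DL}_{\mathbf J}(a*e_{\lambda_0})\cdot\mathrm{DL}_{\mathsf L}(1_{\mathsf L(\lambda)}).\tag{a}$$
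The character $I=\mathrm{DL}_{\mathsf L}(1_{\mathsf L(\lambda_0)})$ is induced from the trivial character of a Sylow $p$-subgroup, so $I(\bar u)\ne0$. By (D2), (D4) and (3.1),
$$\mathrm{DL}_{\mathbf J}(a*e_{\lambda_0})=\eta\operatorname{ind}_{K_{\lambda_0}}^J(\kappa|_{K_{\lambda_0}})=\eta\,\kappa I.$$
Hence (a) gives $\mathrm{DL}_{\mathbf J}(a*e_\lambda)(u)=\eta\,\kappa(u)|\mathbf S^F|Q_{\mathbf S}^{\mathsf L}(\bar u)$.

Since $a_n$ is right $U_n$-invariant, (3.1) shows that $\tilde a$ is right invariant under $\mathbf J(\lambda)^{F^n}$. So the trace functions of $a*e_\lambda$ and of $1_{\mathbf V\mathbf J(\lambda)}*b$ differ only by the factor $q^{-n\dim\mathsf L(\lambda)}$. By (D3) and (D2), $\mathrm{DL}_{\mathbf J}(a*e_\lambda)=H_c^*(Y)\otimes_C\sigma$. ∎

### 3.3. The tensor product formula

**Theorem 3.3.** *There is a character $\xi$ of $\mathbf S^F$, determined by $(\rho,\mathbf S)$, such that for all characters $\theta$ of $\mathbf S^F$,*
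$$H_c^*(Y)\otimes_{\mathbf S^F\times C}(\theta\otimes\sigma)=\eta\,\kappa\otimes R_{\mathbf S}^{\mathsf L}(\theta\xi).$$

*Proof.* Let $t\in\mathbf S^F$. The connected centralizer $\mathbf J_t$ has unipotent radical $\mathbf K^t$ and reductive quotient $\mathsf L_t=Z_{\mathsf L}(\bar t)^\circ$. Write $e=i_{\mathbf K}(f)$ with $f\in\widehat{\mathbf C}$, and put $e^t=i_{\mathbf K^t}(f)$.

By Proposition 2.5, $\Pi_n(e^t)=\{\nu_t;\ \nu\in\Pi_n(e)\}$ for every $n$. This set is stable under $\mathbf J_t^{F^n}$, so $e^t$ is $\mathbf J_t$-stable. Thus $\rho_t$ has a canonical extension $\kappa_t$ to $J_t$. Let $\zeta(t)$ be the root of unity with $\kappa(th)=\zeta(t)\rho_t(h)$ for $h\in K^t$. We claim that
$$\kappa(tu)=\zeta(t)\kappa_t(u)\quad\text{for every $p$-element } u\in J_t.\tag{a}$$

Choose a rational cocharacter $\mu$ of $\mathbf J_t$ with $u\in(K_\mu)^t$. Choose an $F$-stable maximal torus $\mathbf S'$ of $\mathbf J_t$ through which $\mu$ factors. Then $\mathbf S'$ contains $t$ and fixes $e_\mu$. Apply Proposition 2.5 to the action of $\mathbf S'$ on $\mathbf K_\mu$. It shows that, on $(K_\mu)^t$, the function $u\mapsto\kappa(tu)$ is a root of unity times an irreducible character with $\mathbf S'$-stable label. This character is split along $\mu$ by Lemma 2.4, and restricting to $K^t$ shows that it extends $\rho_t$. By the uniqueness of split extensions it agrees with $\kappa_t$. This proves (a).

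Let $\mathcal R_\theta$ be the left side of the theorem, and let $su$ be a Jordan decomposition in $J$. Let $Y_t\subseteq\mathbf J_t$ be the analogue of $Y$. By Lang's theorem, the fixed locus of $z\mapsto szt^{-1}$ on $Y$ is the disjoint union of the $hY_t$, where $h$ runs over $\{h\in J;\ h^{-1}sh=t\}/J_t$.

Define signs by $r_{\mathbf K^t}(\sigma)=\eta(t)\rho_t$, and put $\psi=\eta(\cdot)\zeta(\cdot)^{-1}$. Combining [DL, Theorem 3.2], Lemma 3.2 for $\mathbf J_t$, and (a), we get
$$\mathcal R_\theta(su)=\frac{\kappa(su)}{|J_s|}\sum_{\substack{h\in J\\ t=h^{-1}sh\in\mathbf S}}(\theta\psi)(t)\,Q_{\mathbf S}^{\mathsf L_t}(\bar h^{-1}\bar u\bar h).$$
By Schur–Zassenhaus, the index set maps onto $\{\bar h\in\mathsf L^F;\ \bar h^{-1}\bar s\bar h\in\mathbf S\}$, with fibres of size $|K^s|$. So the character formula [DL, Theorem 4.2] gives $\mathcal R_\theta=\kappa\cdot R_{\mathbf S}^{\mathsf L}(\theta\psi)$, where $R_{\mathbf S}^{\mathsf L}$ is extended linearly to functions on $\mathbf S^F$.

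It follows that $\langle\theta\psi,1\rangle_{\mathbf S^F}=\langle\mathcal R_\theta,\kappa\rangle_J$ is an integer for every $\theta$. So $\psi$ is a virtual character. Its values are roots of unity, so it has norm one. Hence $\psi=\eta\xi$ for a character $\xi$. ∎

## 4. Polystable representations

We use the following facts on the enlarged building $\mathcal B$ of $G$ over $k$; see [KP] and [MP].

We replace each Moy–Prasad subgroup over $\breve k$ by its identity component. This changes at most the filtration of a wild torus, and preserves the commutator relations and the Iwahori decompositions. Fix $R>0$, and let $\mathbf G_{x,r}$ be the quotient of the group of level $r$ by the group of level $R$. Then $\mathbf G_{x,r}^F=G_{x,r}/G_{x,R}$. We identify its representations and subgroups with their inflations and preimages. Our constructions are compatible with inflation when $R$ increases.

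Let $S$ be an unramified $k$-torus with centralizer $M$, and let $x$ lie in the building of $M$. The Teichmüller part of $S$ is an $F$-stable torus $\mathbf S\subseteq\mathbf G_{x,0}$, with $\mathbf G_{x,r}^{\mathbf S}=\mathbf M_{x,r}$. Tori of $\mathsf G_x$ lift to the parahoric group scheme, uniquely up to conjugacy by the pro-unipotent radical. So every $F$-stable torus of $\mathbf G_{x,0}$ arises in this way.

A geodesic line through $x$ has the form $x+\mathbb R\lambda$ in an apartment. It determines opposite parabolic subgroups $P_{\pm\lambda}=M_\lambda U_{\pm\lambda}$. The groups $P_\lambda$ and $U_\lambda$ depend only on the positive ray. In statements involving only these groups, we may replace $\lambda$ by an integral cocharacter. Two rays from $x$ with opposite initial directions form a line. The group $U_\lambda\cap G_{x,0}$ fixes the positive ray, and $G_{x,0+}$ fixes a neighbourhood of $x$.

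For $y=x+t\lambda$ with $t>0$,
$$M_\lambda\cap G_{y,r}=M_\lambda\cap G_{x,r},\qquad U_\lambda\cap G_{x,r}\subseteq G_{y,r+},\qquad U_{-\lambda}\cap G_{y,r}\subseteq G_{x,r+}.\tag{4.1}$$
For $y$ close to $x$,
$$G_{x,r+}\subseteq G_{y,r+}\subseteq G_{y,r}\subseteq G_{x,r}.\tag{4.2}$$

For $r>0$, a representation $\sigma\in\operatorname{Irr}(M_\lambda\cap G_{x,r})$ thus gives a split representation $i_y(\sigma)$ of $G_{y,r}$, for every $y$ on the line. The *$U_\lambda$-invariants* of a representation of a subgroup $K$ are its $(U_\lambda\cap K)$-invariants.

### 4.1. The definition

Let $0<r<R$. Put $\mathbf H=\mathbf G_{x,0+}$ and $\mathbf A=\mathbf G_{x,r}/\mathbf G_{x,r+}$. The group $\mathbf A$ is commutative, and $\mathbf H$ acts trivially on it.

For $e\in\widehat{\mathbf G_{x,r}}$, let $[e]$ be its $\mathbf H$-orbit, and let $\Gamma_e\subseteq\mathsf G_x$ be the stabilizer of $[e]$. By Lemma 2.3, $[e]$ lies over a unique class $[e_+]$ of level $r+$. Moreover, $\mathbf A^*$ acts transitively on the set $E_e$ of classes lying over $[e_+]$.

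The set
$$\{(\chi,g)\in\mathbf A^*\rtimes\mathbf G_{x,0};\ (\chi\otimes{}^ge)*e\ne0\}$$
is constructible by base change. By (B1) it is the stabilizer of $e$, so it is a closed subgroup. Therefore $\Gamma_e$ is closed, and $E_e$ is a homogeneous variety for $\mathbf A^*\rtimes\Gamma_{e_+}$. As a variety, $E_e$ is a quotient group of $\mathbf A^*$, so it is affine. The stabilizer of $[e]$ in $\Gamma_{e_+}$ is $\Gamma_e$. If $e$ is $F$-stable, all of these are defined over $\mathbb F_q$.

This justifies the definitions of *polystable* and *stable* in §1.2, by descending induction on the finitely many jumps at $x$.

We use four results on a possibly disconnected reductive group $\Gamma$ acting on an affine variety $E$ over $\mathbb F_q$. Let $v\in E^F$.

- **(G1)** [Ri] If $\Gamma v$ is closed, the stabilizer of $v$ is reductive.
- **(G2)** [Ke] If $\Gamma v$ is not closed, there is a rational cocharacter $\mu$ such that $\lim_{t\to0}\mu(t)v$ exists and lies outside $\Gamma v$.
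- **(G3)** [BMRT] If $\Gamma v$ is closed, $\mu$ is rational and $\lim_{t\to0}\mu(t)v$ exists, then this limit lies in $\Gamma(\mu)^Fv$.
- **(G4)** [BHMR] If a torus $\mathbf S\subseteq\Gamma$ fixes $v$, then $\Gamma v$ is closed if and only if $Z_\Gamma(\mathbf S)v$ is closed.

### 4.2. Levi subgroups

**Lemma 4.1.** *Let $S$, $M$ and $\mathbf S$ be as above, and let $e\in\widehat{\mathbf G_{x,r}}$ be $F$-stable.*

1. *If $\mathbf S$ fixes $[e]$, then it fixes ${}^he$ for some $h\in G_{x,0+}$.*
2. *Suppose $e=i(f)$ with $f\in\widehat{\mathbf M_{x,r}}$. Then $\Gamma_f=Z_{\Gamma_e}(\mathbf S)$. Moreover, $e$ is polystable for $G$ if and only if $f$ is polystable for $M$.*

*Proof.* In (1), the stabilizer of $e$ in $\mathbf S\mathbf H$ surjects onto $\mathbf S$. An $F$-stable maximal torus of this stabilizer is therefore $H$-conjugate to $\mathbf S$.

For (2), suppose that $e$ and ${}^he$ are both $\mathbf S$-stable, with $h\in\mathbf H$. By conjugacy of maximal tori in the stabilizer of $e$ in $\mathbf S\mathbf H$, we may take $h\in\mathbf H^{\mathbf S}=\mathbf M_{x,0+}$. So $[f]\mapsto[i(f)]$ is injective.

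This map commutes with $\mathsf M_x=Z_{\mathsf G_x}(\mathbf S)$ and with tensoring by $(\mathbf A^*)^{\mathbf S}$. Hence $\Gamma_f=Z_{\Gamma_e}(\mathbf S)$. It also identifies $E_f$ with an orbit of a unipotent group in the affine variety $E_e$, and such an orbit is closed.

Lemma 2.1(2) over a large finite field gives $[e_+]=[i(f_+)]$. So $\Gamma_{f_+}=Z_{\Gamma_{e_+}}(\mathbf S)$. The last assertion follows from (G4) by descending induction. ∎

**Corollary 4.2.** *Proposition 1.1 holds.*

*Proof.* At level $R$ the stabilizer is the reductive group $\mathsf G_x$. By (G1) and induction, $\Gamma_e$ is reductive for polystable $e$. At level $0+$ we have $\mathsf L=\Gamma_e^\circ$, and Proposition 3.1 applies. ∎

### 4.3. Intertwining

A cocharacter $\mu$ decomposes $\mathbf A$ into negative, zero and positive parts. The group $\mathbf A^*(\mu)$ is the annihilator of the zero and positive parts.

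**Lemma 4.3.** *Let $\rho\in\operatorname{Irr}G_{x,r}$ be polystable. Let $c$ be a ray from $x$, with parabolic subgroup $P$ and unipotent radical $U$. If $\rho$ has nonzero $U$-invariants, then $c$ extends to a line along which $\rho$ is split.*

*Proof.* We use descending induction, the case $r=R$ being trivial. Put $K'=G_{x,r+}(P\cap G_{x,r})$. Choose constituents $\rho'\subseteq\rho|_{K'}$ and $\rho_+\subseteq\rho'|_{G_{x,r+}}$ with nonzero $U$-invariants. By induction, $c$ extends to a line along which $\rho_+$ is split. Let $\mu$ be an integral cocharacter defining the same pair of parabolic subgroups.

Since $U_{-\mu}\cap K'\subseteq G_{x,r+}$, the representation $\rho'$ is split, say $\rho'=i_{K'}(\sigma)$. Both $\rho$ and $i_x(\sigma)$ contain $\rho'$. So $\rho=i_x(\sigma)\otimes\chi$ for a character $\chi$ of $G_{x,r}/K'$, that is, for some $\chi\in\mathbf A^*(\mu)^F$.

Let $e$ and $e_0$ be the labels of $\rho$ and $i_x(\sigma)$. Then $\mu$ fixes $e_0$, so it is a cocharacter of $\Gamma_{e_+}$, and $\lim_{t\to0}\mu(t)[e]=[e_0]$. By (G3), $[{}^ue]=[e_0]$ for some $u\in U\cap G_{x,0}$. By Lemmas 4.1(1) and 2.4, ${}^{hu}\rho$ is split along $\mu$ for some $h\in G_{x,0+}$.

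The element $hu$ fixes an initial segment of $c$. So $(hu)^{-1}$ carries the negative half of our line to a ray opposite to $c$. The representation $\rho$ has nonzero invariants for this ray, as required. ∎

**Lemma 4.4.** *Let $y\in x+\mathbb R\lambda$ and $K'=G_{y,s}$, with $s>0$. Let $K$ be a compact open subgroup with $K'\cap P_{-\lambda}\subseteq K$ and $K\cap U_\lambda\subseteq K'$. Suppose $\rho'\in\operatorname{Irr}K'$ has nonzero $U_\lambda$-invariants and intertwines a representation $\rho$ of $K$. Then the $U_\lambda$-invariants of $\rho$ and of $\rho'$ share a constituent as $(M_\lambda\cap K')$-modules.*

*Proof.* The $U_\lambda$-invariants of $\rho'$ generate it under $K'\cap P_{-\lambda}$. So a nonzero intertwining map $\rho'\to\rho$ does not kill them, and it sends them into $\rho^{K\cap U_\lambda}$. ∎

**Proposition 4.5.** *Let $x\ne y$. Let $\rho\in\operatorname{Irr}G_{x,r}$ and $\rho'\in\operatorname{Irr}G_{y,r}$ be polystable, and suppose they intertwine. Then, for some line through $x$ and $y$ and some polystable $\sigma$, we have $\rho=i_x(\sigma)$ and $\rho'=i_y(\sigma)$.*

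*Proof.* We use descending induction on the jumps at $x$ and at $y$. The hypotheses of Lemma 4.4 below all follow from (4.1).

Some constituent $\rho_+'$ of $\rho'|_{G_{y,r+}}$ intertwines $\rho$, and hence a constituent of $\rho|_{G_{x,r+}}$. By induction, $\rho'_+$ is split along a line through $x$ and $y$. Apply Lemma 4.4 with $K'=G_{y,r+}$ and $K=G_{x,r}$. It shows that $\rho$ has nonzero invariants for the ray from $x$ through $y$ on this line. By Lemma 4.3, $\rho$ is split along a line $\ell_1$ through $x$ and $y$.

By Lemma 4.4, $\rho'$ has nonzero invariants for the ray of $\ell_1$ from $y$ through $x$. By Lemma 4.3, this ray extends to a line $\ell_2$ along which $\rho'=i_y(\sigma)$.

Orient $\ell_2$ from $x$ to $y$. By Lemma 4.4, the invariants of $\rho$ for the positive ray contain $\sigma$. The negative rays of $\ell_1$ and $\ell_2$ coincide, so $\rho$ is split along $\ell_2$. Thus $\rho=i_x(\sigma)$, and $\sigma$ is polystable by Lemma 4.1(2). ∎

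### 4.4. Existence

**Theorem 4.6.** *Let $\pi$ be a smooth representation of $G(k)$ with $\pi^{G_{z,R}}\ne0$ for some $z\in\mathcal B$. Then $\pi$ contains a polystable representation of $G_{x,0+}$ for some $x$.*

*Proof.* Let $X_r$ be the set of $x$ such that $\pi$ contains a polystable representation of $G_{x,r}$. These sets are $G(k)$-stable and increase with $r$, and $X_R\neq\emptyset$.

*Step 1. For $0<r<R$, if $X_{r+}\neq\emptyset$ then $X_r\ne\emptyset$.*

Consider the pairs $(x,\rho)$ such that $\rho\in\operatorname{Irr}G_{x,r}$ occurs in $\pi$ and lies over a polystable representation of $G_{x,r+}$. Choose one with $[G_{x,r}:G_{x,r+}]$ minimal, and let $e$ be the label of $\rho$.

Suppose that $e$ is not polystable. By (G2), there is a rational cocharacter $\mu$ of $\Gamma_{e_+}$ such that $v=\lim_{t\to0}\mu(t)[e]$ exists and differs from $[e]$. Lift $\mu$ to $G$. The base point $v$ identifies $E_e$, equivariantly for $\mu$ and $F$, with a quotient group of $\mathbf A^*$. Hence $[e]=\chi\otimes v$ for some $1\ne\chi\in\mathbf A^*(\mu)$. The stabilizer of $v$ in $\mathbf A^*(\mu)$ is contracted by $\mu$, so it is connected, and we may take $\chi$ rational.

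By Lemmas 4.1(1) and 2.4, after conjugating $\rho$ by $G_{x,0+}$ we have $\rho=i_x(\sigma)\otimes\chi$ along $\mu$. Let $\sigma_+$ be a constituent of $\sigma$ at level $r+$. Then $i_x(\sigma_+)$ occurs in $\rho$, so $\sigma_+$ is polystable by Lemma 4.1(2).

Put $y=x+t\mu$ with $t>0$ small. By (4.1) and (4.2),
$$G_{y,r}=G_{x,r+}(P_\mu\cap G_{x,r})\subseteq\ker\chi\subsetneq G_{x,r},\qquad G_{y,r+}\supseteq G_{x,r+}.$$
So $\pi$ contains $i_y(\sigma)$, which lies over the polystable representation $i_y(\sigma_+)$. This contradicts the minimality.

*Step 2. For $0\le s<R$, the set $X_{s+}$ is closed.*

Let $x$ lie in its closure. For $y$ near $x$, (4.2) leaves finitely many possibilities for the group $G_{y,s+}$, and for an irreducible representation of it trivial on $G_{y,R}$. The building is locally finite. So there are a facet $\mathcal F$, a group $K\supseteq G_{x,s+}$ and $\rho\in\operatorname{Irr}K$ occurring in $\pi$, such that $x$ lies in the closure of
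$$Q=\{y\in\mathcal F;\ G_{y,s+}=K,\ \rho\text{ is polystable at }y\}.$$

For distinct $y,y'\in Q$, Proposition 4.5 gives a line through them and a polystable $\sigma$ with $\rho=i_y(\sigma)$. By Lemma 4.1(2), $i_z(\sigma)$ is polystable for every $z$ on this line. For $z\in[y,y']$ we have $G_{z,s+}=K$ and $i_z(\sigma)=\rho$. So $Q$ is convex.

If $x\notin Q$, then $Q$ contains a half-open segment $(x,y]$. Take $y'\in(x,y)$. The line above lies in an apartment, which contains $\overline{\mathcal F}$. Hence the line passes through $x$. The polystable representation $i_x(\sigma)$ occurs in $\rho$ by Lemma 2.1(2), so $x\in X_{s+}$.

*Step 3.* Let $r_0=\inf\{r>0;\ X_r\ne\emptyset\}$. Since $G_{x,r}=G_{x,r'}$ for $r'$ slightly smaller than $r$, this infimum is not attained. The sets $X_{s+}$ for $r_0<s<R$ are nested, nonempty and closed, and $G(k)\backslash\mathcal B$ is compact. So their intersection $X_{r_0+}$ is nonempty. By Step 1, $r_0=0$. ∎

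## 5. The decomposition and the inner product formula

*Proof of Theorem 1.2(1).* Put $\mathbf K=\mathbf G_{x,0+}$ and $\mathbf C=\mathbf K^{\mathbf S}=\mathbf M_{x,0+}$. Choose a central cocharacter $\lambda$ of $M_{\breve k}$ defining $U$. Let $f$ be the label of $\sigma$, and put $e=i(f)$ and $\rho=j_{\mathbf K}(\sigma)$.

By Lemma 4.1(2), $e$ is polystable, and $Z_{\Gamma_e}(\mathbf S)^\circ=\Gamma_f^\circ=\mathbf S$. So $\mathbf S$ is a maximal torus of $\mathbf J$, with centralizer $\mathbf T$. The stabilizer of $e$ in $\mathbf U_{x,0}$ is contracted by $\lambda$, so it equals $\mathbf J(\lambda)$. With $\mathbf V=\mathbf K(-\lambda)$, write
$$\overline{\mathbf U}_{x,0+}\mathbf U_{x,0}=\mathbf V\mathbf J(\lambda)\sqcup\Omega,\qquad \Omega=\mathbf V\big(\mathbf U_{x,0}\setminus\mathbf J(\lambda)\big).$$
Both parts are normalized by $\mathbf T$. The contribution of the first part to $\mathcal R_M^G(\phi)$ is induced from $H_c^*(Y)\otimes_{\mathbf T^F}\phi$. By Theorem 3.3 it has the required form.

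It remains to show that $\Omega$ contributes nothing. Put $a=1_\Omega*f$. The set $\mathbf U_{x,0}\setminus\mathbf J(\lambda)$ is stable under left multiplication by $\mathbf K(\lambda)$. So, up to shift,
$$a\cong X_f*1_{\mathbf U_{x,0}\setminus\mathbf J(\lambda)},$$
and hence $a\cong e*a$ by Lemma 2.4.

The complex $a$ is supported on cosets $\mathbf Kg$ with ${}^ge\ne e$. On each of them, $e*a*e$ vanishes by (B1). Thus $a*e=0$, and (D1) gives
$$\mathcal D(a)\cong\mathcal D(e*a)\cong\mathcal D(a*e)=0.$$
By (D4), $\sigma$ occurs in $\mathcal D_{\mathbf C}(f)$. So (D2) shows that $H_c^m(\wp^{-1}\Omega)\otimes_C\sigma=0$ in every degree $m$. ∎

*Proof of Theorem 1.2(2).* Apply Mackey's formula to (1). Since $K$ is normal, an element $g$ contributes only if ${}^g\rho\cong\rho'$, and then ${}^g\mathbf J=\mathbf J'$. Every $g$ counted on the right side also satisfies ${}^g\rho\cong\rho'$. Working one coset $gJ$ at a time, we may assume that $\rho=\rho'$, and compare the inner product over $J$ with the count in $J/\mathbf T^F$.

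If $\mathbf S$ and $\mathbf S'$ are not $J$-conjugate, their images are not $\mathsf L^F$-conjugate. Both sides then vanish, by [DL, Theorem 6.8].

Otherwise we may assume $\mathbf S=\mathbf S'$. Then $\sigma=\sigma'$ by Proposition 2.5. The two signs agree, and so do the two characters $\xi$. The group $N_J(\mathbf S)/\mathbf T^F$ is the rational Weyl group of $\mathbf S$ in $\mathsf L$. It fixes $\rho$, and hence $\sigma$ and $\xi$. The formula again follows from [DL, Theorem 6.8]. ∎

## 6. Application to supercuspidal representations

For a polystable $\rho\in\operatorname{Irr}G_{x,0+}$ and a smooth representation $\pi$ of $G(k)$, write
$$\pi_\rho=\kappa\otimes\pi[\rho],\qquad \pi[\rho]=\operatorname{Hom}_{G_{x,0+}}(\kappa,\pi).$$
Then $\pi[\rho]$ is a representation of $\mathsf L^F$.

### 6.1. Jacquet modules

We use the following theorem of Howlett and Lehrer [HL]. Let $\mathsf U$ and $\mathsf V$ be the unipotent radicals of opposite parabolic subgroups of a finite reductive group. Then $\varepsilon_{\mathsf U}$ is injective on the $\mathsf V$-invariants of every representation.

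**Proposition 6.1.** *Let $\rho\in\operatorname{Irr}G_{x,0+}$ be polystable and split along a rational cocharacter $\lambda$. If $\pi[\rho]^{\mathsf L(\lambda)^F}\neq0$, then the Jacquet module $\pi_{U_\lambda}$ is nonzero.*

*Proof.* Write $\rho=i_x(\sigma)$. For $y\in x+\mathbb R\lambda$, the representation $\rho_y=i_y(\sigma)$ is polystable by Lemma 4.1(2). Let $\kappa_y$, $\mathbf J_y$ and $\mathsf L_y$ be attached to it, and put $\mathsf U=\mathsf L_y(\lambda)^F$ and $\mathsf V=\mathsf L_y(-\lambda)^F$.

Let $U_y$ and $U_y^+$ be the intersections of $U_\lambda$ with $G_{y,0}$ and $G_{y,0+}$. Define $V_y$ and $V_y^+$ in the same way from $U_{-\lambda}$. By Lemma 2.1(1),
$$W_y:=\varepsilon_{U_y^+}\varepsilon_\sigma\varepsilon_{V_y^+}\pi=\kappa_y^{U_y^+}\otimes\pi[\rho_y].$$
Elements of $U_y$ outside $J_y(\lambda)$ move $\rho_y$. Hence, by (3.1):

(a) the operator $\varepsilon_{\rho_y}\varepsilon_{U_y}$ acts on $W_y$ as a nonzero multiple of $1\otimes\varepsilon_{\mathsf U}$.

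Let $y_\pm=y\pm t\lambda$ with $t>0$ small. By (4.1), (4.2) and (3.1),
$$W_{y_+}=\varepsilon_{U_y}W_y,\qquad W_{y_-}=\varepsilon_{U_y^+}\varepsilon_\sigma\varepsilon_{V_y}\pi\subseteq\kappa_y^{U_y^+}\otimes\pi[\rho_y]^{\mathsf V}.$$
For the inclusion, note that $W_{y_-}\subseteq W_y$, and that $\varepsilon_{\rho_y}\pi^{V_y}$ is fixed by $J_y(-\lambda)$. By (a) and [HL], the map $\varepsilon_{U_y}:W_{y_-}\to W_{y_+}$ is injective.

The hypothesis and (a) provide a nonzero $w\in W_{x_+}$. Along the line, the groups $G_{y,0+}$ are locally constant away from a discrete set. Crossing these points one at a time, we find that $\varepsilon_{U_y}w\ne0$ for all $y$ on the positive ray. The groups $U_y$ exhaust $U_\lambda(k)$, so $w$ has nonzero image in $\pi_{U_\lambda}$. ∎

### 6.2. Cuspidal triples

Let $[x]$ be the image of $x$ in the reduced building, and let $G_{[x]}\subseteq G(k)$ be its stabilizer. A *cuspidal triple* $(x,\rho,\tau)$ consists of a polystable $\rho\in\operatorname{Irr}G_{x,0+}$ and an irreducible cuspidal representation $\tau$ of $\mathsf L^F$. We also require every rational central cocharacter of $\mathsf L$ to come from $Z(G)$. Equivalently, $\tau^{\mathsf L(\lambda)^F}=0$ for each rational cocharacter $\lambda$ of $\mathsf L$ not coming from $Z(G)$.

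**Theorem 6.2.**

1. *Let $(x,\rho,\tau)$ be a cuspidal triple, and let $\tilde\tau\in\operatorname{Irr}G_{[x]}$ contain $\kappa\otimes\tau$. Then $\text{c-ind}_{G_{[x]}}^{G(k)}\tilde\tau$ is irreducible and supercuspidal.*
2. *Let $\pi$ be irreducible and supercuspidal. If $\rho\in\operatorname{Irr}G_{x,0+}$ is polystable and $\tau\subseteq\pi[\rho]$ is irreducible, then $(x,\rho,\tau)$ is a cuspidal triple.*
3. *Every irreducible supercuspidal representation arises as in (1). It determines $([x],\rho,\tau)$ up to $G(k)$-conjugacy.*

*Proof.* (1) Suppose that a polystable $\rho'\in\operatorname{Irr}G_{y,0+}$ intertwines $\tilde\tau$. We claim that $[y]=[x]$.

After conjugating by $G_{[x]}$, we may assume that $\rho'$ intertwines $\kappa\otimes\tau$. Suppose $[y]\neq[x]$. By Proposition 4.5, $\rho$ and $\rho'$ are split along a line from $x$ to $y$, whose direction $\lambda$ is not central. So $\lambda$, taken integral, is a cocharacter of $\mathbf J$. By (4.1), Lemma 4.4 applies with $K=J$ and $K'=G_{y,0+}$. It shows that $\kappa\otimes\tau$ has nonzero $J(\lambda)$-invariants. By (3.1), $\tau^{\mathsf L(\lambda)^F}\ne0$, a contradiction.

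In particular, only elements of $G_{[x]}$ intertwine $\tilde\tau$. The usual irreducibility criterion gives (1).

(2) Lift a rational cocharacter of $\mathsf L$ to $\mathbf J$, and then to $G$. The representation $\rho$ is split along the lift, by Lemma 2.4. Now apply Proposition 6.1.

(3) By Theorem 4.6 and (2), a supercuspidal $\pi$ contains $\kappa\otimes\tau$ for a cuspidal triple. It therefore contains some $\tilde\tau$ as in (1), and equals its compact induction.

Suppose $\pi$ also contains a polystable $\rho'$ at $y$. By Mackey's formula and the claim in (1), we may conjugate so that $[y]=[x]$, and then $\pi_{\rho'}\subseteq\tilde\tau$. Since $\kappa$ is canonical, uniqueness follows from Clifford theory. ∎

### 6.3. Realization of supercuspidal representations

*Proof of Theorem 1.4.* Take $R$ large enough for $\pi$ and for the data under consideration. For a datum $(M,x,\phi)$ with associated representation $\rho$, Theorem 1.2 gives
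$$\langle\mathcal R_M^G(\phi),\pi\rangle_{G_{x,0}}=\pm\langle R_{\mathbf S}^{\mathsf L}(\theta\xi),\pi[\rho]\rangle_{\mathsf L^F}.\tag{6.1}$$

(1) By Theorem 4.6, $\pi[\rho]\neq0$ for some polystable $\rho$, with label $e$. The space $\pi[\rho]$ is finite dimensional by admissibility. The regular character of $\mathsf L^F$ is a linear combination of Deligne–Lusztig characters [DL, Proposition 7.5]. So $\langle R_{\mathbf S}^{\mathsf L}(\theta'),\pi[\rho]\rangle\neq0$ for some $F$-stable maximal torus $\mathbf S\subseteq\mathbf J$ and some character $\theta'$.

Let $S$ be an unramified torus with Teichmüller part $\mathbf S$, and put $M=Z_G(S)$. By Lemma 2.4 and Proposition 2.5, $e=i(f)$ and $\rho=j(\sigma)$ for some $\sigma\in\Pi(f)$. By Lemma 4.1(2), $f$ is polystable and $\Gamma_f^\circ=Z_{\mathsf L}(\mathbf S)=\mathbf S$. The maximal unramified central torus of $M$ contains $S$ and fixes $f$, so it equals $S$. Hence $\sigma$ is stable. Taking $\theta=\theta'\xi^{-1}$ in (6.1) proves (1).

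(2) By Theorem 6.2(2), $\pi[\rho]$ is cuspidal, and the split center of $\mathsf L$ comes from $Z(G)$. If (6.1) is nonzero, then $\mathbf S$ lies in no proper rational parabolic subgroup of $\mathsf L$, by [DL, Proposition 8.2]. So its split part comes from $Z(G)$, and the datum is elliptic.

Extend a constituent of $\mathcal R_M^G(\phi)$ occurring in $\pi$ by the central character of $\pi$. Its compact induction surjects onto $\pi$. The surjection splits, because $\pi$ is projective among smooth representations with this central character.

(3) To a polystable pair $(x,\rho)$, attach the triple formed by $M$, the image of $x$, and $f$, as in the proof of (1). By conjugacy of maximal tori in $\mathbf J$ and of their lifts, its $G(\breve k)$-conjugacy class does not depend on $\mathbf S$. Every constituent of $\mathcal R_M^G(\phi)$ contains the associated $\rho$. So it suffices to show that two polystable pairs $(x,\rho)$ and $(y,\rho')$ occurring in $\pi$ give the same class.

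Since $\pi$ is irreducible, we may conjugate so that $\rho$ and $\rho'$ intertwine. If $x=y$, they coincide. Otherwise, Proposition 4.5 gives $\rho=i_x(\sigma_0)$ and $\rho'=i_y(\sigma_0)$ along a line with direction $\lambda$. Let $f_0$ be the label of $\sigma_0$.

Choose an $F$-stable maximal torus $\mathbf S$ of the stabilizer of $f_0$ in $(\mathbf M_\lambda)_{x,0}$. It contains the Teichmüller part of the split center of $M_\lambda$. By Lemma 4.1(2), it is maximal in the groups $\mathbf J$ at both $x$ and $y$.

Write $f_0=i(f)$ with respect to $\mathbf S$. Over a large finite field, compute invariants along $N\lambda+\mu$, with $\mu$ regular and $N\gg0$. This shows that the labels of $\rho$ and $\rho'$ are the images of $f$ under $i$, at $x$ and at $y$ respectively. Finally, $x$ and $y$ differ by a central translation of the building of $M$. This proves (3).

(4) By the hypothesis and the proof of Theorem 1.2(2), $\theta\xi$ is in general position for $\mathsf L$. The split part of $\mathbf S$ comes from $Z(G)$. So $\tau=\pm R_{\mathbf S}^{\mathsf L}(\theta\xi)$ is irreducible and cuspidal, by [DL, Theorems 6.8 and 8.3], and $(x,\rho,\tau)$ is a cuspidal triple. The assertion follows from Theorems 1.2(1) and 6.2(1). ∎
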